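\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Prescribed singular sets for minimizing harmonic maps and area minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\p}{\partial}
\newcommand{\D}{\Delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\maketitle

\begin{abstract}
We show that an energy minimizing map from the Euclidean $n$-ball, $n\geq4$, into a smooth closed manifold can be singular on an arbitrary closed subset of an $(n-3)$-plane. The same scheme realizes every closed subset of $\R^m$ as the singular set of an area minimizing hypersurface in $\R^{8+m}$, for a smooth conformally flat metric. Both codimensions are optimal, and to our knowledge these are the first minimizers with fractal singular sets in either problem.
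\end{abstract}

\tableofcontents

\section{Introduction}

The study of singular sets in geometric variational problems has recently advanced in two opposite directions. Naber and Valtorta \cite{NV1,NV2} obtained rectifiability and measure bounds without any analyticity assumption. Simon \cite{S3} then discovered that, in a smooth metric, a {\sl stable} minimal hypersurface can be singular on any closed subset of a linear subspace. In this paper we prove that {\sl minimizers} can be just as irregular, in the two classical problems of the theory.

We first recall the setting. Let $B\subset\R^n$ be the Euclidean unit ball and $(N,g)$ a smooth closed Riemannian manifold. A map $U\in W^{1,2}(B,N)$ is energy minimizing if it minimizes
$$\int_B\sum_{i=1}^n g(\p_iU,\p_iU)$$
among all maps in $W^{1,2}(B,N)$ with the same trace. Schoen and Uhlenbeck \cite{SU} proved that its singular set is discrete if $n=3$, and has Hausdorff dimension at most $n-3$ in general. This set is $(n-3)$-rectifiable, by \cite{S1} for analytic targets and by \cite{NV1} for smooth ones. For maps from $B^4$ to $\Sp^2$, Hardt and Lin \cite{HL} showed that it consists locally of finitely many points and H\"older curves. The general theory does not decide whether singular sets always have such a structure. It leaves open whether they can have infinitely many gaps, or non-integer dimension.

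The picture for area minimizing hypersurfaces in a manifold of dimension $8+m$ is parallel. The singular set is discrete if $m=0$, and is $m$-rectifiable in general \cite{Fe,S2,NV2}. Almgren asked whether the singular set of an area minimizing current can be a Cantor type set \cite[Problem 5.4]{Br}.

The closest known examples are the following. Simon \cite{S3} realized every closed subset of $\R^m$ by a strictly stable hypersurface in $\R^{8+m}$, but his theorem does not assert that it minimizes area. Liu \cite{Liu} answered Almgren's question for smooth metrics in higher codimension. Very recently Jiang, Li and Yu \cite{JLY} realized compact null subsets of an axis as singular sets of {\sl stationary} harmonic maps, again by correcting a smooth metric.

Our first theorem treats minimizing maps.

\begin{thm}\label{thm-maps}
Let $n\geq4$, let $K\subset\R^{n-3}$ be any closed set, and let $N$ be any closed manifold of dimension at least $n+1$. Then there are a $C^\infty$ metric $g$ on $N$ and an energy minimizing map $U:B\to(N,g)$ whose singular set is exactly $(\{0\}\times K)\cap B$.
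\end{thm}

The second one answers Almgren's question in codimension one, for smooth metrics.

\begin{thm}\label{thm-area}
Let $m\geq1$ and let $K\subset\R^m$ be any closed set. Then there are a $C^\infty$ conformally flat metric $g$ on $\R^{8+m}$ and an open set $E$ such that $\p E$ is area minimizing for $g$ and its singular set is exactly $\{0\}\times K$. For any given $k$, the metric can be chosen arbitrarily close to the Euclidean one in $C^k(\R^{8+m})$.
\end{thm}

Here area minimizing means that $E$ minimizes the $g$-perimeter under all compactly supported modifications.

\begin{rem}
Every real number in $[0,n-3]$, respectively in $[0,m]$, is therefore the dimension of the singular set of a minimizer. That set can also be totally disconnected and have positive measure in the top dimension. By the results recalled above, the numbers $3$ and $8$ cannot be lowered. Our metrics are not real analytic, and we make no claim about analytic targets or about Euclidean minimal hypersurfaces.
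\end{rem}

The proofs resemble in outline the gluing scheme used by Hyder and Sire \cite{HyS} for the singular $Q$-curvature problem, which goes back to Mazzeo and Pacard \cite{MP}. A radial model solution at a small scale $\ve$ is placed on each normal space of a submanifold. The error is small in spaces weighted by the distance to the submanifold. It is removed by a right inverse of the linearized operator, which is bounded uniformly in $\ve$ for weights dictated by the indicial roots. In \cite{HyS,MP} the model is singular and $\ve$ is constant on each component. Here the model is smooth and becomes a cone at $\ve=0$, and $\ve$ is a function whose zero set is $K$. We apply the right inverse until the remaining error can be absorbed into a smooth metric. The idea of such an absorption, and the symmetric ansatz for hypersurfaces, are due to Simon \cite{S3}.

For maps we choose a model with a component which converges logarithmically, a phenomenon known from \cite{AS,GW} (see also \cite{W} for the use of non-analytic targets). Powers of the distance then become flat functions on the target, and a single correction is enough. Minimality is proved with a null Lagrangian, in the spirit of \cite{Lin,CH}, and with a conformal normalization of the kind used for calibrations in \cite{Z,Liu}. For hypersurfaces we correct to infinite order, and then use a strict version of the sub-calibration of De Philippis and Paolini \cite{DPP}.

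\section{Preliminaries}

\subsection{Function spaces}

We write $z=(x,y)\in\R^d\times\R^m$. For maps $d=3$ and $n=3+m$, while for hypersurfaces $d=4$. The word radial always refers to $x$. Fix a smooth function $\sigma:\R^m\to[0,1]$ with zero set $K$ and with bounded derivatives of every order, for instance a rapidly convergent sum of bump functions. For a small parameter $\tau\in(0,\frac14)$ set
$$\ve(y)=\tau e^{-1/\sigma(y)},\qquad \rho=\sqrt{|x|^2+\ve^2},\qquad\lambda=\log\frac1\ve,$$
with $\ve=0$ on $K$. Then $\ve$ is smooth and vanishes to infinite order on $K$. Since $\lambda\geq1/\sigma\geq1$, we have
\begin{equation}\label{eps}
|\p^\beta\ve|\leq C_\beta\lambda^{2|\beta|}\ve\quad\text{in }\R^m\setminus K.
\end{equation}
Throughout the paper, constants are independent of $\tau$.

Let $D=\{|x|<\frac12,\ y\notin K\}$. A smooth function $f$ on $D$, depending on $\tau$, belongs to $S^{\mu,\nu}$ if for all multi-indices $\alpha,\beta$ there is a constant $C$ such that
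$$|\p_x^\alpha\p_y^\beta f|\leq C\lambda^C\ve^\mu\rho^{\nu-|\alpha|}\quad\text{in }D.$$
A derivative in $y$ thus costs only a power of $\lambda$, which any positive power of $\ve$ absorbs.

\begin{lem}\label{lem-spaces}
\begin{itemize}
\item[i)] The indices add under multiplication. The derivative $\p_x$ lowers $\nu$ by one, and $\p_y$ preserves $S^{\mu,\nu}$. The class grows when $\mu$ or $\nu$ decreases, and $S^{\mu,\nu}\subset S^{\mu-s,\nu+s}$ for $s\geq0$.
\item[ii)] If $|\nabla^j\Theta|\leq C_j(1+|\cdot|)^{\nu-j}$ on $\R^d$ for every $j$, then $\Theta(x/\ve)\in S^{-\nu,\nu}$. Moreover $\ve^\mu\in S^{\mu,0}$, $\rho^\nu\in S^{0,\nu}$ and $(\log\rho)^{\pm1}\in S^{0,0}$.
\item[iii)] A smooth function of finitely many elements of $S^{0,0}$, whose values stay in a fixed compact subset of its domain, lies in $S^{0,0}$.
\item[iv)] Suppose that a smooth function on $\{y\notin K\}$ and all its derivatives are locally $O(\ve^\delta)$ for some $\delta>0$. Then its extension by zero is smooth and vanishes to infinite order on $\{y\in K\}$.
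\end{itemize}
\end{lem}

\begin{proof}
Item i) follows from the Leibniz rule and $\ve\leq\rho<1$. For ii) use \eqref{eps}, the identity
$$\p_{y_i}[\Theta(x/\ve)]=-\frac{\p_{y_i}\ve}{\ve}\;\frac x\ve\cdot\nabla\Theta(x/\ve),$$
and $\frac12\leq|\log\rho|\leq\lambda$. Item iii) is the chain rule. Item iv) holds because $\ve^\delta=O(\mathrm{dist}(y,K)^2)$.
\end{proof}

\subsection{The model solutions}

We need one model for each problem. The two propositions below are proved in the appendix.

Write the points of $\Sp^3\times\R$ as $(u,\ell)$, with $u=(u',u_4)\in\R^3\times\R$. Set $p=(1+\ell^3)u\in\R^4$ and
$$g_0=\Big((1+\ell^3)(3-|u'|^2)+3\ell^4|u'|^2\Big)\Big((1+\ell^3)|du|^2+3\,d\ell^2\Big)-\sum_{j=1}^3dp_j^2.$$
Where $\ell\neq0$ we can use $X=e^{-1/\ell}u\in\R^4$ as coordinates. Then $p$ is a radial vector field, so $p=\nabla\varphi$ for a radial function $\varphi(X)$. Its Hessian is
$$H=dp\cdot dX=|X|\big((1+\ell^3)|du|^2+3\,d\ell^2\big).$$
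As a matrix in the coordinates $X$, it is given by
\begin{equation}\label{H}
|X|H=(1+\ell^3)(I-u\otimes u)+3\ell^4\,u\otimes u .
\end{equation}
Therefore
\begin{equation}\label{g0}
g_0=(H_{11}+H_{22}+H_{33})H-\sum_{j=1}^3dp_j^2 .
\end{equation}
Our convention is $(\alpha\wedge\beta)(P,Q)=\alpha(P)\beta(Q)-\alpha(Q)\beta(P)$.

\begin{prop}\label{model-map}
There are $\ell_1,c_0\in(0,1)$ such that, at every point with $|\ell|\leq\ell_1$, the tensor $g_0$ is positive definite and
\begin{equation}\label{model-ineq}
\sum_{i,j=1}^3(dp_i\wedge dp_j)(P_i,P_j)\leq\sum_{i=1}^3g_0(P_i,P_i)
\end{equation}
for all triples of tangent vectors. If $\ell\neq0$, equality holds for $P_i=\p/\p X_i$, and there is a hyperplane of triples on which \eqref{model-ineq} holds with the factor $1-c_0\ell^8$ on the right.
\end{prop}

The model maps are $x\mapsto X=(x,\ve)$, with $\ve\geq0$ constant. They give equality in \eqref{model-ineq}, and are singular only for $\ve=0$.

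Next, for a positive function $w$ on a Euclidean domain, put $W=(1+|\nabla w|^2)^{1/2}$ and
$$\CC(w)=|\nabla w|^2\D w-\nabla^2w(\nabla w,\nabla w),\qquad \PP(w)=w\D w+w\,\CC(w)-3W^2 .$$
We have
\begin{equation}\label{EL}
\dv\big(w^3W^{-1}\nabla w\big)-3w^2W=w^2W^{-3}\PP(w).
\end{equation}
Consider the hypersurface $\{|\xi|=w\}$, with $\xi\in\R^4$. Its mean curvature, that is, the divergence of the unit normal pointing towards larger $|\xi|$, equals $-\PP(w)/(wW^3)$. The function $|x|$ on $\R^4$ solves $\PP=0$ and gives the Simons cone. Our second model is its well-known smoothing \cite{BDG,HaS}.

\begin{prop}\label{model-area}
There is a smooth radial solution $\phi=\phi(r)$ of $\PP(\phi)=0$ in $\R^4$ with $\phi(0)=1$ and $\nabla^2\phi(0)=\frac34I$. Its derivative $\phi'$ is increasing, and
$$(r/\phi)^2<\phi'<r/\phi<1,\qquad \phi-r\phi'\geq c(1+r)^{-2}\qquad\text{for }r>0,$$
with $c>0$. Moreover $|\nabla^j(\phi-r)|\leq C_jr^{-2-j}$ for $r\geq1$ and $j\geq0$.
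\end{prop}

\subsection{Approximate solutions}

In both models we now replace the constant scale by the function $\ve(y)$.

\subsubsection{Maps}

Let $T=\Sp^3\times\R\times\R^m$, with points $(u,\ell,\eta)$. Components of tensors on $T$ refer to the global coordinates $(e^\ell u,\eta)\in\R^{n+1}$. We regard $p$ and $g_0$ as defined on $T$. For $|x|<\frac12$ and $\rho>0$ set
$$U(x,y)=\Big(\frac{(x,\ve(y))}{\rho},\ \frac1{\log(1/\rho)},\ y\Big),$$
so that $X=(x,\ve(y))$ along $U$. Let $\kappa=e^{-1/\ell}$ for $\ell>0$ and $\kappa=0$ for $\ell\leq0$. The smooth map
$$V:T\to\R^n,\qquad V=(\kappa u',\eta),$$
satisfies $V\circ U=\mathrm{id}$.

By Lemma \ref{lem-spaces}, the function $1/\ell$ and all smooth functions of $(u,\ell)$ belong to $S^{0,0}$ when evaluated along $U$. Hence, componentwise along $U$,
\begin{equation}\label{frames}
\p_iU\in S^{0,-1},\quad dV_i\in S^{0,1}\quad(i\leq3),\qquad\quad \p_iU,\ dV_i\in S^{0,0}\quad(i>3).
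\end{equation}
In particular $d(h\circ V)\in S^{\mu,\nu}$ along $U$ whenever $h\in S^{\mu,\nu}$.

\subsubsection{Hypersurfaces}

On $D$ set
$$w_0=\ve\,\phi(x/\ve),\qquad Z=(\phi-r\phi')(x/\ve).$$
Then $w_0$ is comparable to $\rho$. Lemma \ref{lem-spaces} and Proposition \ref{model-area} give
\begin{equation}\label{w0}
w_0\in S^{0,1},\qquad Z^{\pm1}\in S^{\pm2,\mp2},\qquad \nabla_yw_0=Z\,\nabla\ve\in S^{1,0}.
\end{equation}
Let $\PP_x$ be the operator $\PP$ in the variables $x$ alone, so that $\PP_x(w_0)=0$. Let $L$ be the linearization of $\PP_x$ at $w_0$.

\begin{lem}\label{lem-error}
We have $\PP(w_0)\in S^{1,1}$. If $v\in S^{0,2}$ and $h\in S^{\mu,\nu}$ with $\mu\geq0$ and $\nu\geq2$, then $Lh\in S^{\mu,\nu-1}$ and
$$\PP(w_0+v+h)-\PP(w_0+v)-Lh\in S^{\mu,\nu}.$$
\end{lem}

\begin{proof}
Each nonconstant monomial of $\PP(w)$ has $k$ factors $w$ and $k$ derivatives, with $k=2$ or $4$. The number of $y$-derivatives is even.

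In $\PP(w_0)-\PP_x(w_0)$, each monomial has at most $k-2$ derivatives in $x$, and one of its factors comes from $\nabla_yw_0\in S^{1,0}$. It thus lies in $S^{1,(k-1)-(k-2)}=S^{1,1}$.

A monomial with one factor $h$ and the other factors in $S^{0,1}$ lies in $S^{\mu,\nu-1}$. It gains a power of $\rho$ if it contains a $y$-derivative, or if another factor is $v$ or $h$. The remaining monomials add up to $Lh$.
\end{proof}

\section{Linearized operator on the normal spaces}

\subsection{Indicial roots}

For $r=|x|\gg\ve$, the action of $L$ on radial functions is modelled on the linearization at the cone, namely $h\mapsto rh''+6h'+6h/r$. The indicial roots are $-2$ and $-3$. The first corresponds to the positive solution $Z$ of $LZ=0$, obtained by differentiating the model in $\ve$. For maps we only need to invert $\D_x$ in $\R^3$, whose radial roots are $0$ and $-1$. In both cases we work with weights above the larger root, and no boundary condition is imposed.

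\subsection{A uniform right inverse}

\begin{lem}\label{lem-inverse}
Let $A>0$ and $f$ be radial, with $A^{-1}\in S^{-\mu_0,-\nu_0}$ and $f\in S^{\mu,\nu}$. If $\nu>-d$ and $\nu-\nu_0>-2$, then $\dv_x(A\nabla_xh)=f$ has a radial solution $h\in S^{\mu-\mu_0,\nu-\nu_0+2}$.
\end{lem}

\begin{proof}
For $j\geq0$ let $I_jf(x,y)=\int_0^1t^jf(tx,y)\,dt$. From $t\rho(x,y)\leq\rho(tx,y)\leq\rho(x,y)$ we get
$$t^{|\alpha|}\rho(tx,y)^{\nu-|\alpha|}\leq t^{\min(\nu,0)}\rho(x,y)^{\nu-|\alpha|}.$$
Hence $I_j$ preserves $S^{\mu,\nu}$ when $\nu>-j-1$. For radial $f$ we have $\dv_x(x\,I_{d-1}f)=f$ and $\nabla_x(|x|^2I_1f)=xf$. So we can take $h=|x|^2I_1(A^{-1}I_{d-1}f)$.
\end{proof}

\begin{prop}\label{prop-inverse}
Let $d=4$ and $\nu>-2$. For every radial $f\in S^{\mu,\nu-1}$ there is a radial $h\in S^{\mu,\nu}$ with $Lh=f$.
\end{prop}

\begin{proof}
Let $W_0=(1+|\nabla_xw_0|^2)^{1/2}$. Linearizing \eqref{EL} on radial functions, we see that $w_0^2W_0^{-3}L$ is the sum of $\dv_x(w_0^3W_0^{-3}\nabla_x\,\cdot\,)$ and a term of order zero. As $LZ=0$, the equation $L(Zk)=f$ is equivalent to
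$$\dv_x(A\nabla_xk)=w_0^2W_0^{-3}Zf\in S^{\mu+2,\nu-1},\qquad A=w_0^3W_0^{-3}Z^2 .$$
Lemma \ref{lem-inverse} applies with $(\mu_0,\nu_0)=(4,-1)$ and gives $k\in S^{\mu-2,\nu+2}$. Take $h=Zk$.
\end{proof}

\section{Correction of the target metric}\label{sec-target}

In this section $d=3$. We leave $U$ unchanged, and perturb both sides of \eqref{model-ineq} so that $U$ gives equality. Subscripts on $\ve$, and on the functions $f$ and $\Psi$ below, denote derivatives in $z\in\R^n$. Thus $\ve_i=0$ for $i\leq3$.

\subsection{Correction along the map}

In the next lemma, functions on $D$ are viewed as functions on a neighborhood of $U(D)$ by composing with $V$. Set
\begin{equation}\label{q}
q_i=p_i\quad(i\leq3),\qquad q_i=p_4\,\ve_i\quad(i>3).
\end{equation}

\begin{lem}\label{lem-along}
There are functions $a_{ijk}=-a_{jik}\in S^{1,0}$, and a symmetric $2$-tensor $\gamma$ on $T$ along $U|_D$ with components in $S^{1,0}$, such that the forms
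\begin{equation}\label{omega}
\omega_{ij}=dq_i\wedge dq_j-\sum_{k>3}da_{ijk}\wedge dV_k,\qquad 1\leq i,j\leq n,
\end{equation}
satisfy
\begin{equation}\label{kernel}
\sum_{j=1}^n\omega_{ij}(\,\cdot\,,\p_jU)=(g_0+\gamma)(\p_iU,\,\cdot\,),\qquad i=1,\dots,n.
\end{equation}
\end{lem}

\begin{proof}
Let $f(x,y)=\varphi(x,\ve(y))$, so that $q_i\circ U=f_i$. By \eqref{g0},
\begin{equation}\label{g0U}
g_0(\p_iU,\,\cdot\,)=\D_xf\,(dq_i-p_4\,d\ve_i)-\sum_{j\leq3}f_{ij}\,dq_j .
\end{equation}
Along $U$, the function $p_4\D_xf$ is radial and lies in $S^{0,-1}$. Lemma \ref{lem-inverse} with $A=1$ provides $\Psi\in S^{0,1}$ such that
$$\D_x\Psi=p_4\D_xf.$$
Put $a_{ijk}=\Psi_i\ve_{jk}-\Psi_j\ve_{ik}\in S^{1,0}$. Then
$$\omega_{ij}=dq_i\wedge dq_j-d\Psi_i\wedge d\ve_j-d\ve_i\wedge d\Psi_j,$$
and the left-hand side of \eqref{kernel} is
$$\theta_i=\D f\,dq_i-\D\ve\,d\Psi_i-\D\Psi\,d\ve_i+\sum_{j=1}^n\big(\Psi_{ij}\,d\ve_j+\ve_{ij}\,d\Psi_j-f_{ij}\,dq_j\big).$$
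The matrix $\theta_i(\p_kU)$ equals
$$\D f\,\nabla^2f-(\nabla^2f)^2-\D\ve\,\nabla^2\Psi-\D\Psi\,\nabla^2\ve+\nabla^2\Psi\,\nabla^2\ve+\nabla^2\ve\,\nabla^2\Psi ,$$
which is symmetric. So, for the errors $e_i=\theta_i-g_0(\p_iU,\cdot)$, the matrix $e_i(\p_kU)$ is symmetric too. By \eqref{g0U},
\begin{align*}
e_i={}&(p_4\D_xf-\D_x\Psi)\,d\ve_i+\D_yf\,dq_i-\D\ve\,d\Psi_i-\D_y\Psi\,d\ve_i\\
&+\sum_{j>3}\big(\Psi_{ij}\,d\ve_j+\ve_{ij}\,d\Psi_j-f_{ij}\,dq_j\big).
\end{align*}
The first term vanishes by the choice of $\Psi$. For $j>3$, the quantities $f_j=p_4\ve_j$, $dq_j$ and $d\ve_j$ are in $S^{1,0}$. Hence $\D_yf\in S^{1,0}$ and $f_{ij}\in S^{1,-1}\subset S^{0,0}$. Also $\Psi_{ij}\in S^{0,0}$ for $j>3$, and $dq_i,d\Psi_i\in S^{0,0}$ for every $i$. It follows that $e_i\in S^{1,0}$.

Now define
$$\gamma=\sum_i\big(dV_i\otimes e_i+e_i\otimes dV_i\big)-\sum_{i,k}e_i(\p_kU)\,dV_i\otimes dV_k .$$
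This tensor is symmetric, and $\gamma(\p_iU,\cdot)=e_i$ because $dV_i(\p_kU)=\delta_{ik}$. By \eqref{frames}, both $dV_i$ and $\sum_k\p_kU\otimes dV_k$ lie in $S^{0,0}$. Thus $\gamma\in S^{1,0}$.
\end{proof}

\subsection{Extension to the target}

The logarithmic coordinate $\ell$ is used in the following lemma.

\begin{lem}\label{lem-extension}
For every $h\in S^{1,0}$ there is a smooth function $\tilde h$ on $\{|\ell|<1\}\subset T$ which coincides with $h\circ V$ near every point of $U(D)$ in this set. It vanishes to infinite order where $\ell\leq0$ or $\eta\in K$, and
$$|\nabla^j\tilde h|\leq C_j(\tau\kappa)^{1/4}\quad\text{for every }j\geq0.$$
\end{lem}

\begin{proof}
Here $\ve$ and $\lambda$ are evaluated at $\eta$. Fix $\chi_0\in C_c^\infty((\frac14,4))$ equal to $1$ near $1$. For $\ell>0$ and $\eta\notin K$ let
$$\tilde h=\chi_0\big(|u'|^2+\ve^2\kappa^{-2}\big)\,h\circ V,$$
and let $\tilde h=0$ elsewhere. The argument of $\chi_0$ is $(\rho\circ V)^2/\kappa^2$, which equals $1$ on the image of $U$.

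Where the cut-off is nonzero we have $\rho\circ V\geq\kappa/2$ and $\ve\leq2\kappa$. The second inequality shows that $\tilde h$ is smooth on $\{\eta\notin K\}$, and that $1/\ell\leq2\lambda$ on its support. There, every derivative of $\kappa u'$ is $O(\lambda^C\kappa)$, and every derivative of the cut-off is $O(\lambda^C)$. In the chain rule, the loss $\rho^{-1}$ of each $x$-derivative of $h$ is therefore compensated by a factor $\kappa$. This gives
$$|\nabla^j\tilde h|\leq C\lambda^C\ve\leq C\ve^{1/2}\leq C(\tau\kappa)^{1/4}$$
on the support. Lemma \ref{lem-spaces} iv) gives smoothness across $\{\eta\in K\}$.
\end{proof}

From now on we replace $\ve_i$ in \eqref{q}, the functions $a_{ijk}$ in \eqref{omega}, and the components of $\gamma$ by these extensions. The identity \eqref{kernel} is unaffected when $y\notin K$. When $y\in K$ and $x\neq0$, the function $\ve$ and all the extensions vanish to infinite order, and \eqref{kernel} reduces to \eqref{g0U}. So it holds there as well.

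For an $n$-tuple $P=(P_1,\dots,P_n)$ of tangent vectors at a point of $\{|\ell|<1\}$ define
\begin{equation}\label{N}
\NN(P)=\sum_{i,j=1}^n\omega_{ij}(P_i,P_j)+\frac1n\Big(\sum_{i=1}^ndV_i(P_i)\Big)^2 .
\end{equation}
For a metric $g$ we write $g(P)=\sum_ig(P_i,P_i)$.

\begin{prop}\label{prop-calibration}
There is $\ell_0\in(0,\ell_1)$, depending only on $n$, with the following property. For $\tau$ small there is a smooth metric $\hat g$ on $\OO=\{|\ell|<\ell_0\}$ such that $\NN(P)\leq\hat g(P)$ for all $P$. Equality holds for $P=dU(z)$ whenever $U(z)\in\OO$.
\end{prop}

\begin{proof}
For $\tau$ small, $g_1=g_0+\gamma+\sum_{i=1}^ndV_i^2$ is a metric on $\{|\ell|\leq\ell_1\}$. Let $\Lambda_1\geq\Lambda_2\geq\dots$ be the eigenvalues of the quadratic form $\NN$ with respect to $g_1(P)$. By \eqref{kernel} and $V\circ U=\mathrm{id}$, the bilinear form associated with $\NN$ satisfies
$$\NN(dU,P)=\sum_{i,j}\omega_{ij}(P_i,\p_jU)+\sum_idV_i(P_i)=\sum_ig_1(\p_iU,P_i).$$
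Thus $dU\neq0$ is an eigenvector with eigenvalue $1$.

We compare $(g_1,\NN)$ with the pair
$$G_0=g_0+|d\eta|^2,\qquad \NN_0(P)=\sum_{i,j\leq3}(dp_i\wedge dp_j)(P_i,P_j)+\frac1n\Big(\sum_{i>3}dV_i(P_i)\Big)^2.$$
The last term is at most $\frac mn\sum_i|d\eta(P_i)|^2$. By Proposition \ref{model-map}, the largest eigenvalue of $\NN_0$ with respect to $G_0$ is $1$; at $\ell=0$ this follows by continuity. The second eigenvalue is at most $1-c\ell^8$, where $c=\min(c_0,3/n)$.

The two pairs coincide for $\ell\leq0$. By Lemma \ref{lem-extension}, the pairs, and hence their ordered eigenvalues, differ by at most
\begin{equation}\label{difference}
C_n\kappa^{1/2}+C(\tau\kappa)^{1/4}.
\end{equation}
The first term comes from $dV_1,dV_2,dV_3$, and $C_n$ depends only on $n$. Since $\kappa=e^{-1/\ell}$, we can choose first $\ell_0=\ell_0(n)$ and then $\tau$ so that \eqref{difference} is at most $c\ell^8/4$ for $0<\ell<\ell_0$. In that range
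$$\Lambda_2\leq1-\tfrac34c\ell^8,\qquad \Lambda_1\geq1-\tfrac14c\ell^8 .$$
Consequently $\Lambda_1=1$ on the image of $U$.

We claim that $\Lambda_1$ is smooth on $\OO$. It equals $1$ for $\ell\leq0$. For $\ell>0$ it is a simple root of the characteristic polynomial. The coefficients of this polynomial are smooth on $\OO$, and its derivative at $\Lambda_1$ is bounded below in modulus by a multiple of a power of $\ell$. By implicit differentiation, every derivative of $\Lambda_1$ is bounded by a power of $1/\ell$. On the other hand, \eqref{difference} gives $\Lambda_1-1=O(\ell^k)$ for every $k$. Interpolation on balls of radius comparable to $\ell$ shows that all derivatives of $\Lambda_1$ are also $O(\ell^k)$ for every $k$. This proves the claim.

The metric $\hat g=\Lambda_1g_1$ has the required properties.
\end{proof}

\section{Correction of the hypersurface}\label{sec-hyper}

In this section $d=4$. The error must now vanish to infinite order in $\rho$, so we iterate the right inverse.

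\begin{prop}\label{prop-w}
There is a smooth radial function $w$ on $D$ such that $w-w_0\in S^{1/2,2}$, $w=|x|$ for $|x|\geq\frac13$, and $\PP(w)\in S^{1/2,\nu}$ for every $\nu$.
\end{prop}

\begin{proof}
We construct radial functions $h_j\in S^{1,j+1}$, $j\geq1$, such that $w_j=w_0+h_1+\dots+h_j$ satisfies $\PP(w_j)\in S^{1,j+1}$. For $j=0$ this bound is in Lemma \ref{lem-error}. Given $w_{j-1}$, Proposition \ref{prop-inverse} yields $h_j\in S^{1,j+1}$ with $Lh_j=-\PP(w_{j-1})$. Lemma \ref{lem-error} then gives the bound for $\PP(w_j)$.

We sum the series by Borel's method. Let $\chi$ be smooth, with $\chi=1$ on $[0,\frac34]$ and $\chi=0$ on $[1,\infty)$. The functions $\chi(\rho/s)$ satisfy the estimates of $S^{0,0}$ uniformly in $s>0$. Since $\lambda^C\ve^{1/2}$ is bounded, there are numbers $s_j\to0$, independent of $\tau$, such that
$$\big|\p_x^\alpha\p_y^\beta\big(\chi(\rho/s_j)h_j\big)\big|\leq2^{-j}\ve^{1/2}\rho^{j-|\alpha|}\quad\text{for }|\alpha|+|\beta|\leq j.$$
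Put $\bar w=w_0+\sum_{j\geq1}\chi(\rho/s_j)h_j$. Each function $(1-\chi(\rho/s_j))h_j$ lies in $S^{1,\nu}$ for all $\nu$. Hence $\bar w-w_j\in S^{1/2,j+1}$ for every $j\geq1$.

Finally let
$$w=\chi(3|x|)\,\bar w+(1-\chi(3|x|))\,|x|.$$
The difference $w-\bar w$ is supported in $|x|\geq\frac14$. By the decay of $\phi-r$ it belongs to $S^{1/2,\nu}$ for all $\nu$. So $w-w_j\in S^{1/2,j+1}$, and Lemma \ref{lem-error} gives $\PP(w)\in S^{1/2,j}$ for every $j$.
\end{proof}

Extend $w$ to $\R^{4+m}$ by $w=|x|$ outside $D$. By \eqref{w0} and Proposition \ref{prop-w},
\begin{equation}\label{close}
|w/w_0-1|+|\nabla w-\nabla_xw_0|+\rho\,|\nabla^2w-\nabla_x^2w_0|\leq C\tau^{1/4}\quad\text{in }D.
\end{equation}
Using also Lemma \ref{lem-spaces} iv), we see that for $\tau$ small $w$ is Lipschitz, vanishes on $\{0\}\times K$, and is smooth and positive elsewhere. We write $b=|\nabla w|$.

\begin{lem}\label{lem-convex}
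For $\tau$ small, $w\,\CC(w)\geq2.98\,b^{13/5}$ wherever $w>0$.
\end{lem}

\begin{proof}
Outside $D$ the function $w$ has the same $2$-jet as $|x|$, so $b=1$ and $w\,\CC(w)=3$. Fix $\delta>0$ such that $\phi\nabla^2\phi\geq\frac12I$ and $\phi'\leq\frac1{20}$ for $r\leq\delta$.

Suppose that $|x|\leq\delta\ve$. For $\tau$ small, \eqref{close} shows that $b\leq\frac1{10}$, and that the trace of $w\nabla^2w$ on any hyperplane of $\R^{4+m}$ is at least $1$. Taking a hyperplane orthogonal to $\nabla w$, we get $w\,\CC(w)\geq b^2\geq3b^{13/5}$.

Suppose that $|x|\geq\delta\ve$. For the model, Proposition \ref{model-area} gives
$$\phi\,\CC(\phi)=3(\phi')^3\phi/r\geq3(\phi')^{5/2}\geq3(\phi')^{13/5}.$$
Since $\phi'\geq\phi'(\delta)>0$ in this region, the conclusion follows from \eqref{close}.
\end{proof}

\section{Proofs of Theorems \ref{thm-maps} and \ref{thm-area}}

\begin{proof}[Proof of Theorem \ref{thm-maps}]
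Let $r_0=\frac12e^{-1/\ell_0}$, which depends only on $n$. After replacing $K$ by $r_0K$, it is enough to construct the map on the ball $B'$ of radius $r_0$ and then to rescale. Take $\tau<r_0$ as in Proposition \ref{prop-calibration}. Then the image of $B'$ under $U$ has compact closure $Q$ in $\OO$.

The map $U$ is smooth where $\rho>0$, and $|\nabla U|\leq C/|x|$. As $x\in\R^3$, we get $U\in W^{1,2}$. If $y_0\in K$, the first component of $U(x,y_0)$ is $(x/|x|,0)$, so $U$ has no continuous representative near $(0,y_0)$. The singular set is therefore $(\{0\}\times K)\cap B'$.

Since $\OO$ is an open subset of $\R^{n+1}$, we can identify it with an open subset of $N$. If $\dim N>n+1$, we first take its Riemannian product with a Euclidean space. Multiply the functions $q_i$, $a_{ijk}$ and $V_i$ by a cut-off which is compactly supported in $\OO$ and equals $1$ on an open set $\OO'\supset Q$. Then \eqref{omega} and \eqref{N} define $\NN$ on all of $N$.

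Choose a metric $g_2$ on $N$ so large that $\NN\leq g_2$. Choose $\vartheta\in C_c^\infty(\OO')$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $Q$. The metric $g=\vartheta\hat g+(1-\vartheta)g_2$ satisfies $\NN\leq g$ everywhere, and $\NN(dU)=g(dU)$.

Let $U'\in W^{1,2}(B',N)$ have the same trace as $U$. For $f,h\in W^{1,2}(B')$, the integral of $\p_if\,\p_jh-\p_jf\,\p_ih$ depends only on the traces of $f$ and $h$. By \eqref{omega},
$$\int_{B'}\omega_{ij}(\p_iU',\p_jU')=\int_{B'}\omega_{ij}(\p_iU,\p_jU).$$
Moreover $\dv(V\circ U')$ has mean value $n$, while $\dv(V\circ U)\equiv n$. By Jensen's inequality,
$$\int_{B'}g(dU')\geq\int_{B'}\NN(dU')\geq\int_{B'}\NN(dU)=\int_{B'}g(dU).$$
Hence $U$ is energy minimizing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-area}]
Let $w$ be as in Section \ref{sec-hyper}, and set
$$E=\{(z,\xi)\in\R^{4+m}\times\R^4:\ |\xi|<w(z)\}.$$
Since $w$ is Lipschitz, $\p E=\{|\xi|=w\}$ has locally finite area. It is a smooth embedded hypersurface outside $\{x=\xi=0,\ y\in K\}$. We have $|w-|x||\leq C\ve^{1/4}$, and the right-hand side vanishes to infinite order on $K$. So the tangent cone at each point of $\{x=\xi=0,\ y\in K\}$ is $\{|x|=|\xi|\}$, and all these points are singular.

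\medskip\noindent\textbf{Step 1.} \emph{The metric.} Fix $\zeta\in C_c^\infty((\frac12,2))$ with $\zeta(1)=0$ and $\zeta'(1)=-1$. Put
$$t=\frac{w}{|\xi|},\qquad \EE=\frac{\PP(w)}{(1+b^2)^2},\qquad\psi=\EE\,\zeta(t),$$
with $\psi=0$ if $z\notin D$ or $\xi=0$. Then $\EE\in S^{1/2,\nu}$ for all $\nu$, and $\EE=0$ for $|x|\geq\frac13$. On the support of $\zeta(t)$, both $w$ and $|\xi|$ are comparable to $\rho$. Each derivative thus costs at most $\lambda^C/\rho$, and
$$|\nabla^j\psi|\leq C_j\ve^{1/4}\leq C_j\tau^{1/4}\quad\text{for every }j.$$
By Lemma \ref{lem-spaces} iv), $\psi$ is smooth on $\R^{8+m}$. Let $g$ be $e^{2\psi/(7+m)}$ times the Euclidean metric. It tends to the Euclidean metric in every $C^k$ as $\tau\to0$. Its area element on hypersurfaces is $e^\psi$ times the Euclidean one.

\medskip\noindent\textbf{Step 2.} \emph{A sub-calibration.} Let $\Gamma=\{x=0\}\cup\{\xi=0\}$. Outside $\Gamma$, consider the Euclidean unit normal to the level sets of $|\xi|^{7/2}-w^{7/2}$:
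$$Y=\frac1J\Big(-t^{5/2}\nabla w,\ \frac{\xi}{|\xi|}\Big),\qquad J=(1+t^5b^2)^{1/2}.$$
On $\p E$ it is the outer normal. We claim that, for $\tau$ small,
\begin{equation}\label{sign}
\dv(e^\psi Y)\leq0\ \text{ in }E,\qquad\dv(e^\psi Y)\geq0\ \text{ outside }E.
\end{equation}

Each level set is locally of the form $|\xi|=s(z)$, where
$$\nabla s=t^{5/2}\nabla w,\qquad\nabla^2s=t^{5/2}\Big(\nabla^2w+\frac{5}{2w}(1-t^{7/2})\,\nabla w\otimes\nabla w\Big).$$
In particular $\CC(s)=t^{15/2}\CC(w)$. Substituting in $\dv Y=-\PP(s)/(sJ^3)$ and adding $Y\cdot\nabla\psi$, we obtain
\begin{equation}\label{divY}
e^{-\psi}\dv(e^\psi Y)=-\frac{t^{5/2}}{wJ^3}\big(\PP(w)+R+R_1\big),
\end{equation}
where
\begin{align*}
R&=3(1-t^{-3/2})+\tfrac{11}2b^2(1-t^{7/2})+w\,\CC(w)(t^5-1),\\
R_1&=J^2\Big(\zeta(t)\,w\nabla w\cdot\nabla\EE+\zeta'(t)(tb^2+t^{-1/2})\,\EE\Big).
\end{align*}

Fix $z$ and regard $R$ and $R_1$ as functions of $t>0$. At $t=1$ we have $R=0$ and $R_1=-\PP(w)$. With $\Theta=b^2t^5$, Lemma \ref{lem-convex} gives
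$$t^{5/2}\p_tR=\tfrac92-\tfrac{77}4\Theta+5w\,\CC(w)\,t^{13/2}\geq\tfrac92-\tfrac{77}4\Theta+14.9\,\Theta^{13/10}.$$
By Young's inequality $\Theta\leq\frac{10}{13}\Theta^{13/10}+\frac3{13}$, and $\frac{770}{52}<14.9$. Therefore
$$\p_tR\geq\tfrac3{52}\,t^{-5/2}.$$
The derivative $\p_tR_1$ is supported in $[\frac12,2]$ and is $O(\tau^{1/4})$, uniformly in $z$. So for $\tau$ small, $\PP(w)+R+R_1$ is increasing in $t$ and vanishes at $t=1$. Since $E$ corresponds to $t>1$, \eqref{sign} follows from \eqref{divY}.

\medskip\noindent\textbf{Step 3.} \emph{Minimality.} Let $F$ have locally finite perimeter and agree with $E$ outside a compact subset of a ball $\Omega$. As $\Gamma$ has codimension $4$, there are smooth cut-offs $0\leq\chi_\delta\leq1$ which vanish near $\Gamma$, equal $1$ at distance $\delta$ or more from $\Gamma$, and satisfy $\int_\Omega|\nabla\chi_\delta|\leq C\delta^3$. By \eqref{sign} and the Gauss--Green formula,
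$$-C\delta^3\leq\int(1_F-1_E)\dv(\chi_\delta e^\psi Y)\leq\int_{\Omega\cap\p^*F}e^\psi-\int_{\Omega\cap\p E}\chi_\delta e^\psi .$$
Letting $\delta\to0$, we find that the $g$-perimeter of $E$ in $\Omega$ does not exceed that of $F$.
\end{proof}

\section{Appendix: The radial models}

We prove here the two propositions on the models. The second is essentially contained in \cite{BDG,HaS}. We include an argument because the explicit lower bound on $\phi'$ is needed in Lemma \ref{lem-convex}.

\begin{proof}[Proof of Proposition \ref{model-map}]
At $\ell=0$ we have
$$g_0=(3-|u'|^2)(|du|^2+3\,d\ell^2)-|du'|^2\geq|du|^2+6\,d\ell^2,$$
so $g_0$ is a metric for small $|\ell|$. By continuity it suffices to prove \eqref{model-ineq} for $\ell\neq0$. By \eqref{H}, the eigenvalues of $|X|H$ then lie in $[3\ell^4,2]$ if $\ell_1$ is small.

Both sides of \eqref{model-ineq} are invariant under a simultaneous rotation of $(X_1,X_2,X_3)$ and of the triple $(P_1,P_2,P_3)$. So we may assume that the coordinate vectors $\mathbf e_1,\mathbf e_2,\mathbf e_3$ are $H$-orthogonal at the given point. Complete them to an $H$-orthogonal basis by a vector $\mathbf e$ with $H(\mathbf e,\mathbf e)=1$. Put $h_j=H_{jj}$ and $h=h_1+h_2+h_3$, and write
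$$P_i=\sum_{j=1}^3A_{ji}\mathbf e_j+b_i\mathbf e.$$
Then $dp_j(P_i)=h_jA_{ji}$. By \eqref{g0}, the right-hand side of \eqref{model-ineq} is
$$\sum_{j<k}h_jh_k\sum_i(A_{ji}^2+A_{ki}^2)+h\sum_ib_i^2 .$$
The left-hand side is $2\sum_{j<k}h_jh_k(A_{jj}A_{kk}-A_{jk}A_{kj})$. Denoting by $i'$ the index different from $j$ and $k$, we find that the difference equals
$$\sum_{j<k}h_jh_k\Big((A_{jj}-A_{kk})^2+(A_{jk}+A_{kj})^2+A_{ji'}^2+A_{ki'}^2\Big)+h\sum_ib_i^2 .$$
This is nonnegative, and it vanishes for $P_i=\mathbf e_i$.

On the hyperplane $A_{11}=0$, the sum of the three brackets is at least a fixed positive multiple of $|A|^2$. Since $9\ell^8\leq|X|^2h_jh_k\leq4$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model-area}]
On a small ball of radius $\delta$, the substitution $w=1+\delta^2k(x/\delta)$ turns $\PP(w)=0$ into a small perturbation of $\D k=3$ on the unit ball. The implicit function theorem gives a locally unique solution with $k=0$ on the boundary, which is smooth and radial. After scaling we have a local solution with $\phi(0)=1$ of
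$$\phi''=3\big(1+(\phi')^2\big)\Big(\frac1\phi-\frac{\phi'}r\Big).$$
In particular $\phi''(0)=\frac34$.

Let $a=r/\phi$ and $b=\phi'$, and let a dot denote $r\frac{d}{dr}$. Then
$$\dot a=a(1-ab),\qquad\dot b=3(1+b^2)(a-b).$$
For small $r$ the orbit lies in the region $\{0<a<1,\ a^2<b<a\}$. It cannot leave this region, because
$$\dot a-\dot b=a(1-a^2)>0\quad\text{on }b=a,$$
$$\dot b-2a\dot a=a(1-a)^3(3+4a+3a^2)>0\quad\text{on }b=a^2,$$
and the two corners are equilibria. Hence the solution is global and $b$ is increasing. Since $\dot a\geq a(1-a^2)$, the orbit tends to $(1,1)$.

This equilibrium is a stable node with eigenvalues $-3$ and $-4$, and with eigenvectors $(1,2)$ and $(1,3)$. Along our orbit $1-a<1-b<2(1-a)$, so the orbit is not on the strong stable manifold. Thus $1-a$, $1-b$ and $1-ab$ are all comparable to $r^{-3}$ for $r\geq1$. By the system, all derivatives of $a$ and $b$ in $\log r$ are $O(r^{-3})$. The remaining estimates follow from
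$$\phi-r=\frac{r(1-a)}a,\qquad\phi-r\phi'=\phi\,(1-ab).\qedhere$$
\end{proof}

\end{document}
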